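# Exact limits of compressed sensing with Fourier, Hadamard and Haar matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** An i.i.d. signal is observed in Gaussian noise through a random subset of its coefficients in an orthonormal basis. We prove the replica formula for the mutual information, at every sampling rate and signal-to-noise ratio, for the discrete Fourier, Walsh–Hadamard and cosine bases, and for the Fourier basis of any finite abelian group. This proves a conjecture of Tulino, Caire, Verdú and Shamai. We also prove the formula for Haar bases with no high-temperature assumption, and show that it is an upper bound for every basis in every dimension. Away from phase transitions we obtain the exact minimum mean squared error (MMSE) and the exact optimal error of support recovery.

## 1. Introduction

Reeves and Gastpar [1] asked how accurately a sparsity pattern can be recovered when the sampling rate and the signal-to-noise ratio (SNR) stay fixed as the dimension grows. They proved lower bounds and observed that i.i.d. matrices can be strictly suboptimal. Exact limits are now known for i.i.d. matrices. This paper determines them for the subsampled fast transforms used in practice.

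### Model

Let $\mathbb K$ be $\mathbb R$ or $\mathbb C$, let $\beta=\dim_{\mathbb R}\mathbb K$, and identify $\mathbb K^n$ with $\mathbb R^N$, $N=\beta n$. The signal $X\in\mathbb K^n$ has i.i.d. nonconstant entries with finite second moment. If $\mathbb K=\mathbb C$, their law is assumed invariant under multiplication by $\sqrt{-1}$. Given an orthonormal basis $u_1,\dots,u_n$, we observe
$$\sqrt{\lambda_k}\,u_k^*X+W_k,\qquad k=1,\dots,n.$$
The noise is standard Gaussian in each real coordinate. The known gains $\lambda_k$ are i.i.d. with law $\mu$ on $[0,\Lambda]$. Subsampling at rate $\rho$ and SNR $s$ is the case $\mu=(1-\rho)\delta_0+\rho\delta_s$.

Equivalently, we observe $Y=J^{1/2}X+W$, where $J=\sum_k\lambda_ku_ku_k^*$. Put $I_n=N^{-1}I(X;Y\mid J)$.

Let $\mathsf i(\gamma)$ and $\mathsf m(\gamma)=2\mathsf i'(\gamma)$ be the mutual information and MMSE, per real dimension, of the scalar channel $\sqrt\gamma X_1+W_1$. Fix any $V>\mathbb E|X_1|^2/\beta$ and define
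$$\Psi_\mu(\gamma)=\max_{0\le v\le V}\frac12\int\log\frac{1+\lambda v}{1+\gamma v}\,\mu(d\lambda),\qquad \mathcal I(\mu)=\min_{\gamma\ge0}\{\mathsf i(\gamma)+\Psi_\mu(\gamma)\}.\tag{1}$$
Section 2.1 checks that $\mathcal I(\mu)$ is the replica prediction of [2, 3].

### Previous results

For i.i.d. matrices, the corresponding replica formula was proved by Reeves and Pfister [4] and by Barbier et al. [5]. It was extended in [6] to certain products containing a Gaussian factor.

For Haar bases, Li, Fan, Sen and Wu [7] proved $I_n\to\mathcal I(\mu)$ when $\mu$ is supported in a sufficiently short interval. For subsampling, this means low SNR. The related orthogonally invariant Ising spin glass, which has no planted signal, was recently solved at all temperatures [8].

For the discrete Fourier transform (DFT), Tulino, Caire, Verdú and Shamai [3, §III-B] conjectured the same limit for Bernoulli–Gaussian signals. Their evidence was numerical, since even the replica calculation did not apply. The limit was known for Gaussian signals with known variances [9]. Universality has since been proved for first-order algorithms and convex estimators [10, 11]. Universality of the mutual information and MMSE is posed as an open question in [7]. To my knowledge it has remained open for these bases.

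### Results

**Theorem 1.** For every $n$ and every orthonormal basis, $I_n\le\mathcal I(\mu)$.

**Theorem 2.** $I_n\to\mathcal I(\mu)$ as $n\to\infty$ for each of the following bases:

- **(a)** the Fourier basis of any finite abelian group of order $n$;
- **(b)** the discrete cosine basis (DCT-II), with $\mathbb K=\mathbb R$;
- **(c)** a Haar-distributed basis.

The same limit holds if the gains are a uniformly random permutation of a deterministic list in $[0,\Lambda]$ whose empirical law tends to $\mu$.

Over $\mathbb C$, the basis in (a) consists of the normalized characters. Over $\mathbb R$, it is any orthonormal basis whose vectors have the form $\operatorname{Re}(z\chi)$ with $z\in\mathbb C$ and $\chi$ a character. Thus (a) covers the DFT of every length and dimension, and the Hartley and Walsh–Hadamard transforms. By Theorem 1, no basis carries asymptotically more information.

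**Theorem 3.** In cases (a)–(c) with i.i.d. gains, suppose that $\mathbb E|X_1|^4<\infty$, that $\mu$ is not a point mass, and that (1) has a unique minimizer $\gamma_*$. Let $Y_*=\sqrt{\gamma_*}X_1+W_1$, and let $j$ be uniform in $\{1,\dots,n\}$. Then
$$N^{-1}\mathbb E\|X-\mathbb E[X\mid Y,J]\|^2\to\mathsf m(\gamma_*),$$
and for every bounded measurable $\phi$,
$$\mathbb E[\phi(X_j)\mid Y,J,j]\ \to\ \mathbb E[\phi(X_1)\mid Y_*]\quad\text{in law}.$$
The minimizer is unique for all but countably many rescalings of $\mu$. For subsampling at fixed SNR, it is unique for all but countably many $\rho$.

**Corollary 4 (support recovery).** Under the hypotheses of Theorem 3, let $S$ be the support of $X$, let $\kappa=\mathbb P(X_1\ne0)$, and let $\pi_*=\mathbb P(X_1\ne0\mid Y_*)$. Minimizing over randomized estimators $\hat S$,
$$\min\frac{\mathbb E|S\triangle\hat S|}{n}\to\mathbb E\min\{\pi_*,1-\pi_*\},$$
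$$\min\frac{\max\{\mathbb E|S\setminus\hat S|,\ \mathbb E|\hat S\setminus S|\}}{\kappa n}\to\frac1\kappa\max_{0\le\alpha\le1}\mathbb E\min\{\alpha\pi_*,(1-\alpha)(1-\pi_*)\}.$$

The first criterion is that of [3]. The second is the analogue of the criterion in [1] for an i.i.d. support and expected error counts. We do not optimize distortion over arbitrary matrices, and we give no rate of convergence.

### Idea of the proof

Mutual information is submodular in the gains. If suitable frequencies are forced to share a gain, a Fourier system splits into independent copies of a smaller one. Information per coordinate therefore increases along a chain of subgroups, so its increments tend to zero. We show that small increments force each coefficient's posterior variance to behave as in a Gaussian model. This gives a differential equation whose solution is (1).

The equality-case argument is in the spirit of the doubling proofs of Gaussian extremality by Lieb and by Geng and Nair [12]. The integration step draws on adaptive interpolation and convex selection [13].

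## 2. Preliminaries

We prove Theorems 1 and 2 with side information, which Section 7 needs. Thus the pairs $(X_j,Z_j)$ are i.i.d., and all informations and posteriors, including $\mathsf i$ and $\mathsf m$, are conditional on $Z$. We assume $\mathsf m(0)>0$, so that $\mathsf m>0$ everywhere. Over $\mathbb C$, we assume that $(\sqrt{-1}X_1,\iota(Z_1))$ has the law of $(X_1,Z_1)$ for some measurable bijection $\iota$.

### 2.1 The variational formula

Suppose $\mu$ is not a point mass. The function
$$\gamma_\mu(v)=\int\frac{\lambda\,d\mu}{1+\lambda v}\Big/\int\frac{d\mu}{1+\lambda v}$$
is strictly decreasing. The $v$-derivative in (1) has the sign of $\gamma_\mu(v)-\gamma$. So the maximizer $v$ is unique, and $2\Psi_\mu'(\gamma)=-v/(1+\gamma v)$.

Since $0<\mathsf m(\gamma)<V/(1+\gamma V)$, the minimum in (1) is attained at a critical point in $(0,\Lambda)$. The critical points are exactly the solutions of
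$$\mathsf m(\gamma)=\frac v{1+\gamma v}=\int\frac{v}{1+\lambda v}\,d\mu.\tag{2}$$

For $c>0$, define
$$z(c)=\int\frac{d\mu}{\lambda+c},\qquad \varphi(z(c))=1-cz(c)=\int\frac{\lambda\,d\mu}{\lambda+c},\qquad\varphi(0)=0.$$
Thus $\varphi(z)=zR_\mu(-z)$, where $R_\mu$ is the R-transform. The derivative $\varphi'(z(c))$ is the mean of $\lambda$ under the weight $(\lambda+c)^{-2}d\mu$, which increases with $c$. Hence $\varphi$ is concave and $0\le\varphi'\le\Lambda$. For $0<e<z(0+)$,
$$\int_0^e\frac{\varphi(z)}z\,dz=\max_{c>0}\Big\{\int\log\big(e(\lambda+c)\big)\,d\mu+1-ce\Big\}.\tag{3}$$
Indeed, the maximizer solves $z(c)=e$, both sides have derivative $1/e-c$, and both vanish as $e\downarrow0$.

Consequently (2) says $\gamma=R_\mu(-\mathsf m(\gamma))$. The value $\mathcal I(\mu)$ is the minimum, over its solutions, of
$$\mathsf i(\gamma)+\frac12\int_0^{\mathsf m(\gamma)}(R_\mu(-z)-\gamma)\,dz.$$
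This is Claim 1 of [3], normalized per real dimension.

### 2.2 Gaussian channels

For a real positive semidefinite $N\times N$ matrix $J$, let $F(J)=I(X;J^{1/2}X+W\mid Z)$. Let $C$ be the posterior covariance and $\Sigma=\mathbb EC$. Matrix norms are Frobenius norms unless stated otherwise.

**(F1) Derivatives.** The formulas of [14] give
$$DF(J)[M]=\tfrac12\operatorname{tr}(M\Sigma),\qquad D\Sigma(J)[M]=-\mathbb E[CMC].$$
We use the second only for priors with a finite fourth moment. The function $F$ is increasing and concave, and $\Sigma$ is decreasing, with $\Sigma(sI)=\mathsf m(s)I\preceq VI$. In particular, $F$ is $V/2$-Lipschitz in nuclear norm.

**(F2) Tying gains.** For orthogonal projections $P_k$, all second partial derivatives of $F(J+\sum x_kP_k)$ are nonpositive. So this function is submodular. Lorentz's inequality [15] states that
$$\mathbb E\Phi(\xi_1,\dots,\xi_q)\ge\mathbb E\Phi(\xi_1,\dots,\xi_1)$$
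whenever $\Phi$ is continuous and submodular on a cube and the $\xi_i$ have a common law, whatever their dependence. Thus replacing several independent gains by one shared gain can only decrease $\mathbb EF$.

**(F3) Uniform smoothness.** Suppose $X_1$ is bounded and $P_1,\dots,P_p$ have bounded total rank. Take a fixed polynomial in the entries of $C$ on their ranges. Its expectation at $J+\sum x_kP_k$ is bounded, with bounded derivatives of every order in $x\ge0$, uniformly in $n$ and $J$. By (F1), the derivatives of $F$ are also bounded.

To see this, let $X^1,X^2,\dots$ be independent posterior samples, with posterior mean $\hat X$. Itô's formula for the Gaussian filtering equation gives
$$\partial_{x_k}\mathbb E\phi(X^1,\dots,X^\ell)=\sum_{a<b\le\ell}\mathbb E\big[\phi\cdot\langle X^a-\hat X,P_k(X^b-\hat X)\rangle\big].$$
Iterate, representing $\hat X$ by further samples. Each derivative becomes the expectation of a polynomial in the vectors $P_k(X^a-\mathbb EX)$. Each $X^a$ has the law of $X$, so these vectors have bounded moments by Hoeffding's inequality.

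**(F4) A lower bound.** For mutually orthogonal projections $P_k$ of rank $r$,
$$F\Big(\sum\gamma_kP_k\Big)\ge r\sum\mathsf i(\gamma_k).$$
This is a version of the Zamir–Feder inequality [16]. To prove it, let $J_s=\sum\min(\gamma_k,s)P_k\preceq sI$. Then $\Sigma(J_s)\succeq\mathsf m(s)I$, so $\frac d{ds}F(J_s)\ge\frac r2\mathsf m(s)\,\#\{k:\gamma_k>s\}$. Integrate in $s$.

### 2.3 Reductions

Let $X'_j=X_j\mathbf 1\{|X_j|\le M\}$. Splitting the noise into two independent parts gives, for $0<\epsilon<1$,
$$F_X(J)\le F_{X'}(J/(1-\epsilon))+F_{X-X'}(J/\epsilon),$$
and likewise with $X$ and $X'$ exchanged. By (F1), $|F_X-F_{X'}|/N\to0$ as $M\to\infty$, uniformly in $n$ and $J\preceq\Lambda I$. The case $n=1$ covers $\mathsf i$.

Both $I_n$ and $\mathcal I$ are $V/2$-Lipschitz in $\mu$ for the Wasserstein-1 distance. So **in Sections 3–6 we assume that $X_1$ is bounded and that $\mu$ has a density bounded away from $0$ and $\infty$ on $[0,\Lambda]$.** Then $z(0+)=\infty$, and $\varphi$ is defined on $[0,\infty)$.

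The last sentence of Theorem 2 follows from (F1) by matching the sorted deterministic list with a sorted i.i.d. sample.

## 3. Proof of Theorem 1

Let $J=\sum\lambda_kP_k$, with mutually orthogonal projections of rank $r$. Put $m_k=\operatorname{tr}(P_k\Sigma)/r$. By (F1) and Cauchy–Schwarz,
$$\partial_{\lambda_k}F=\frac r2m_k,\qquad\partial_{\lambda_k}m_k=-\frac1r\mathbb E\|P_kCP_k\|^2\le-m_k^2.$$
Therefore
$$1/m_k-\lambda_k\ \text{ is nondecreasing in }\lambda_k\text{ and is at least }1/V.\tag{4}$$
This is a form of Costa's entropy power inequality [17].

Fix $\gamma\ge0$ and all gains except $\lambda_k$. Let $1/v$ be the value of the quantity in (4) at $\lambda_k=\gamma$. Then $m_k\le v/(1+\lambda_kv)$ for $\lambda_k\ge\gamma$, and the reverse holds for $\lambda_k\le\gamma$. Integrating from $\gamma$ to $\lambda_k$ and averaging gives
$$\mathbb E_{\lambda_k}F-F|_{\lambda_k=\gamma}\le\frac r2\int\log\frac{1+\lambda v}{1+\gamma v}\,d\mu\le r\Psi_\mu(\gamma).$$
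Take $P_k=u_ku_k^*$ and $r=\beta$, and replace the gains by $\gamma$ one at a time. Since $F(\gamma I)=N\mathsf i(\gamma)$, we get $I_n\le\mathsf i(\gamma)+\Psi_\mu(\gamma)$. ∎

## 4. The lower bound for towers

Fix integers $q\ge2$ and $r,w\ge1$. At each level $d\ge0$, a *tower* has a signal space $\mathbb K^{n_0q^d}$ and a family $\mathcal M_d$ of mutually orthogonal real subspaces $E_k$ of dimension $r$. We call these subspaces *modes* and write $P_k$ for their projections. They need not span the space. They are partitioned into a set $\mathcal B_d$ of *bands*, each with $w$ modes. We require two properties.

**(T1)** A partition of coordinates identifies level $d+1$ with $q$ copies of level $d$. The family $\mathcal M_{d+1}$ consists of $q$ *children* of each $k\in\mathcal M_d$. Each child has the form
$$\{(T_1x,\dots,T_qx):x\in E_k\},$$
where the $T_i$ are orthogonal maps of $E_k$ depending on the child. Each band has $q$ child bands, each containing one child of each of its modes.

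**(T2)** If $J=\sum\lambda_kP_k$, then $P_k\Sigma P_l=\mathbf 1_{k=l}\,m_kP_k$.

**Proposition 5.** Give the bands independent gains of law $\mu$, each shared by the modes of its band. Then
$$\liminf_{d\to\infty}\frac{\mathbb EF(J)}{r|\mathcal M_d|}\ge\mathcal I(\mu).$$

### 4.1 Setup

Put $\Theta_{kl}=\mathbb E\|P_k(C-\Sigma)P_l\|^2$, a function of the gains. By (F1) and (T2),
$$\partial_{\lambda_k}F=\frac r2m_k,\qquad\partial_{\lambda_l}m_k=-\frac1r\Theta_{kl}-\mathbf 1_{k=l}\,m_k^2.\tag{5}$$

Suppose every child inherits its parent's gain. Then level $d+1$ consists of $q$ independent copies of level $d$, so $F$ is multiplied by $q$. Moreover, for any children $k'$ of $k$ and $l'$ of $l$,
$$\Theta_{k'l'}=\Theta_{kl}/q.\tag{6}$$
Indeed, by (T1), the $(k',l')$ block of $C-\Sigma$ is the average of $q$ independent centered matrices. Each is a copy of the $(k,l)$ block multiplied on both sides by orthogonal maps.

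Let $\Omega$ be the space of infinite lines of descent of modes, with its uniform probability measure. A *profile* is a function $\gamma:\Omega\to[0,\infty)$ depending on only finitely many levels. For $t\in[0,1]$ and large $d$, use the gains
$$\lambda_k=t\xi_{B(k)}+\gamma_k,$$
where $B(k)$ is the band of $k$ and the $\xi_B$ are i.i.d. with law $\mu$. Define
$$f_d(t,\gamma)=\frac{\mathbb EF(J)}{r|\mathcal M_d|}.$$
By (F2), $f_d\le f_{d+1}$, so $f_d$ increases to a limit $g$. These functions are jointly concave and uniformly Lipschitz for the norm $|t|+\|\gamma\|_{L^1}$. We must prove $g(1,0)\ge\mathcal I(\mu)$.

Write $\psi_d(s)=f_d(t,\gamma+s)$ and $\psi=\lim\psi_d$. Call $(t,\gamma)$ *regular* if $t>0$, $\min\gamma>0$, $\psi$ is differentiable at $0$, and $\liminf_d|\psi_d''(0)|<\infty$.

We have $\int_0^\infty|\psi_d''|\le V/2$. By concavity and Fatou's lemma, for every $t>0$ and every profile $\gamma$, the pair $(t,\gamma+s)$ is regular for almost every $s>0$.

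Fix a regular pair through Lemma 10. Implied constants may depend on this pair, the prior, $\mu$ and the tower, but not on $d$. By concavity and differentiability,
$$\tau_d(s):=\psi_d'(-s)-\psi_d'(s)\quad\text{satisfies}\quad\lim_{s\downarrow0}\limsup_d\tau_d(s)=0.\tag{7}$$

### 4.2 Splitting a few bands gains little

For a set $R$ of bands, let
$$D_k(R)=m_k|_{\xi_R=0}-m_k|_{\xi_R=\Lambda}\ge0.$$
Let $\sigma_d(\epsilon)$ be the supremum of $|\mathcal M_d|^{-1}\sum_k\mathbb ED_k(R)$ over random sets $R$, independent of $\xi$, with $\mathbb E|R|\le\epsilon|\mathcal B_d|$.

**Lemma 6.** $\lim_{\epsilon\downarrow0}\limsup_d\sigma_d(\epsilon)=0$.

*Proof.* Setting $\xi_R$ to $0$ or to $\Lambda$ replaces $\psi_d$ by a concave function within $O(\epsilon)$ of it. The derivative of either function at $0$ lies between $\psi_d'(s)-O(\epsilon/s)$ and $\psi_d'(-s)+O(\epsilon/s)$. Thus $\sigma_d(\epsilon)\le2\tau_d(s)+O(\epsilon/s)$. Apply (7). ∎

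A *cell* is a set of one or two bands of level $d$. Pass to level $d+2$, letting all bands inherit the variables $\xi$ of their ancestors. To *split* a cell is to give independent variables to all grandchildren of its bands.

Let $\Delta_A$ be the increase in $F$ from splitting only the cell $A$, averaged over the variables within $A$. It is a function of the other variables, and it is nonnegative by (F2).

**Lemma 7.** Uniformly over families $\mathcal A$ of disjoint cells, $\sum_{A\in\mathcal A}\mathbb E\Delta_A=o(|\mathcal B_d|)$.

*Proof.* Select each cell of $\mathcal A$ independently with probability $\theta\le\epsilon\le1/2$. Let $R$ be the union of the selected cells, and let $\Phi(\theta)$ be the expectation of $F$ when they are split. By (F2),
$$\Phi(\epsilon)-\Phi(0)\lesssim|\mathcal B_d|(f_{d+2}-f_d).\tag{8}$$
Also $\Phi'(\theta)=\sum_A\Delta_A^\theta$, where $\Delta_A^\theta$ is the expected increase from splitting $A$ when the other selected cells are split.

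We compare $\Delta_A^\theta$ with $\mathbb E\Delta_A$. Fix $R$ and the variables outside $A\cup R$. Write $F(x,y)$, where $x$ lists the variables descended from $A$ and $y$ lists those descended from $R\setminus A$. By submodularity,
$$Q(x,y)=F(x,0)+F(0,y)-F(x,y)-F(0,0)$$
is nonnegative and increasing. It is therefore at most $Q_A:=Q(\Lambda\mathbf 1,\Lambda\mathbf 1)$. Since $F+Q$ is a function of $x$ plus a function of $y$,
$$|\Delta_A^\theta-\mathbb E\Delta_A|\le2\,\mathbb EQ_A.$$

The four configurations defining $Q_A$ are inherited from level $d$. By (5),
$$Q_A\lesssim\max_{\xi_A}\sum_{k\in A}D_k(R\setminus A),$$
where the sum is over the modes in $A$. By (F3), the sum is a bounded, nonnegative, uniformly Lipschitz function of at most two variables. Its maximum is thus at most a constant times the cube root of its mean.

The cell $A$ is unselected with probability at least $1/2$, independently of the rest. So $\mathbb ED_k(R\setminus A)\le2\mathbb ED_k(R)$. Jensen's and Hölder's inequalities now give $\sum_A\mathbb EQ_A\lesssim|\mathcal B_d|\sigma_d(\epsilon)^{1/3}$. With (8),
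$$\frac1{|\mathcal B_d|}\sum_A\mathbb E\Delta_A\lesssim\frac{f_{d+2}-f_d}\epsilon+\sigma_d(\epsilon)^{1/3}.$$
Let $d\to\infty$ and then $\epsilon\downarrow0$. ∎

### 4.3 Small gains force rigidity

**Lemma 8.** For every $\eta>0$ there is $\delta>0$ such that the following holds at every level, for every cell $A$ and every value of the outside variables. If $\Delta_A\le\delta$, then $\Theta_{kl}\le\eta$ for all modes $k,l$ in $A$ and all values of $\xi_A$.

*Proof.* Suppose not, and take counterexamples with $\Delta_A\to0$. Regard $F$ at level $d+2$, minus a constant, as a function of the individual gains of the boundedly many modes descended from $A$. By (F3), a subsequence converges locally uniformly with all derivatives. We may also assume that $|A|$ and the values $\gamma_k$ on $A$ are constant along it.

The relevant functions $m_k$ and $\Theta_{kl}$ at levels $d$, $d+1$ and $d+2$ converge as well. Submodularity, (5) and (6) persist. It suffices to show that $\Theta_{kl}\equiv0$ in the limit, where $\Delta_A=0$.

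*Modes in the same band.* We first identify the equality case of (F2). Let $\Phi$ be smooth and submodular, with $\mathbb E\Phi(\xi)=\mathbb E\Phi(\xi_1,\dots,\xi_1)$ for i.i.d. coordinates of law $\mu$. Let $\xi'$ be an independent copy of $\xi$. The equal mixture of $\xi\vee\xi'$ and $\xi\wedge\xi'$ has marginals $\mu$. By Lorentz's inequality, the nonnegative quantity
$$\Phi(\xi)+\Phi(\xi')-\Phi(\xi\vee\xi')-\Phi(\xi\wedge\xi')$$
has mean zero. Since $\mu$ has full support, it vanishes identically. Hence all mixed partial derivatives of $\Phi$ vanish.

Split $A$ in two stages: first its bands into children, then the children into grandchildren. Each stage has zero expected increase, and within each stage any chosen band $B$ can be split last. So the mixed derivative of $F$ in two distinct children of $B$ vanishes identically. By (5) and (6), $\Theta_{kl}\equiv0$ for $k,l\in B$. This applies to the bands of $A$ and to their children.

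*Modes in different bands.* Let $A=\{B_1,B_2\}$, and work at level $d+1$. Let $x$ be the variable of a child $B$ of $B_1$. Let $y,y'$ be the variables of two children of $B_2$. For all values of the children's variables, we have shown that
$$F_{yy'}=0,\qquad F_{xx}=-\frac{t^2r}2\sum_{k'\in B}m_{k'}^2.\tag{9}$$

Now $F_{yy'}\le0$ for all nonnegative values of the individual mode gains. Since $\min\gamma>0$, the points in (9) are interior maxima of $F_{yy'}$. Thus $\partial_{\lambda_{k'}}F_{yy'}=0$ there, which says $\partial_y\partial_{y'}m_{k'}=0$. Applying $\partial_y\partial_{y'}$ to the second identity in (9) gives
$$\sum_{k'\in B}(\partial_ym_{k'})(\partial_{y'}m_{k'})=0.$$
At an inherited configuration, (5) and (6) show that both factors equal $-\frac t{rq}\sum_{l\in B_2}\Theta_{kl}$, where $k$ is the parent of $k'$. Hence $\Theta_{kl}=0$ for $k\in B_1$ and $l\in B_2$. ∎

### 4.4 The Gaussian variance relation

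Put $b_k=1/m_k-t\xi_{B(k)}$. By (4), $b_k\ge1/V$. By (F1), $m_k\ge\mathsf m(\Lambda+\max\gamma)>0$.

**Lemma 9.** Along any subsequence on which $\psi_d''(0)$ is bounded, $|\mathcal M_d|^{-1}\sum_k\operatorname{Var}(b_k)\to0$.

*Proof.* We use Talagrand's Gaussian inequality [18]. For a Lipschitz function $u$ of independent standard Gaussians,
$$\operatorname{Var}u\le K\sum_i\frac{\|\partial_iu\|_2^2}{1+\log(\|\partial_iu\|_2/\|\partial_iu\|_1)},$$
with $K$ universal. In particular, if $|\partial_iu|\le1$ and $\|\partial_iu\|_1\le\eta<1$ for every $i$, then
$$\operatorname{Var}u\le\frac{2K}{\log(1/\eta)}\sum_i\|\partial_iu\|_1.\tag{10}$$
The density of $\mu$ is bounded below, so $\mu$ is a Lipschitz image of a Gaussian. Hence (10) applies, up to constants, to functions of $\xi$.

Let $a_{BB'}=\sum_{k\in B,\,l\in B'}\mathbb E\Theta_{kl}$. By (5),
$$\partial_{\xi_B}b_k=\frac t{rm_k^2}\sum_{l\in B}\Theta_{kl}.$$
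This derivative is bounded, and its $L^1$ norm is $O(a_{B(k)B})$. The bound on $\psi_d''(0)$ gives $\sum_{B,B'}a_{BB'}\lesssim|\mathcal B_d|$.

Fix a small $\eta>0$. Choose a maximal family of disjoint cells $\{B,B'\}$ with $a_{BB'}>\eta$, allowing $B=B'$, and let $R$ be its union. By Lemmas 7 and 8 and Markov's inequality, the sum of $a_{BB'}$ over this family is $o(|\mathcal B_d|)$. Hence $|R|=o(|\mathcal B_d|)$. By maximality, $a_{BB'}\le\eta$ whenever $B,B'\notin R$.

The modes in $R$ contribute $o(1)$. For the other modes, write
$$\operatorname{Var}b_k=\mathbb E\operatorname{Var}(b_k\mid\xi_{R^c})+\operatorname{Var}\mathbb E[b_k\mid\xi_{R^c}].$$
The first term is $O(\mathbb ED_k(R))$, and its average tends to zero by Lemma 6. By (10), the second has average $O(1/\log(1/\eta))$. Let $\eta\downarrow0$. ∎

Regard $k\mapsto\mathbb Em_k$ at level $d$ as a function $\bar m_d:\Omega\to[0,V]$.

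**Lemma 10.** The functions $\bar m_d$ converge in $L^1(\Omega)$ to some $\bar m$.

*Proof.* Let $\bar m$ be a weak $L^2$ limit point. Take $d'\ge d$, a level-$d$ function $h$ with $|h|\le1$, and $0<s<\min\gamma$. Suppressing $t$,
$$f_d(\gamma)+\frac s2\int h\bar m_d-s\tau_d(s)\le f_d(\gamma+sh)\le f_{d'}(\gamma+sh)\le g(\gamma)+\frac s2\int h\bar m_{d'}.$$
The first inequality holds because, along the segment from $\gamma$ to $\gamma+sh$, each $m_k$ lies between its values at $\gamma+s$ and $\gamma-s$. The last follows from concavity.

Pass to the weak limit in $d'$ and optimize over $h$. Writing $\mathbb E_d$ for conditional expectation on level $d$,
$$\|\bar m_d-\mathbb E_d\bar m\|_1\le2\tau_d(s)+2\big(g(\gamma)-f_d(\gamma)\big)/s.$$
Now use (7) and martingale convergence. ∎

In $m_k=1/(t\xi_{B(k)}+b_k)$, replace $b_k$ by its mean, and set $c_k=\mathbb Eb_k/t$. Up to errors $O(\sqrt{\operatorname{Var}b_k})$,
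$$t\,\mathbb Em_k=z(c_k),\qquad t\,\mathbb E[\xi_{B(k)}m_k]=\varphi(z(c_k)).$$
By Lemmas 9 and 10, $2\partial_tf_d\to\int_\Omega\varphi(t\bar m)/t$ along a subsequence. A concave function lies below its tangent plane. So at every regular pair, for every profile $h$ and $0<\delta\le t$,
$$g(t,\gamma)\ge g(t-\delta,\gamma+\delta h)+\frac\delta2\int_\Omega\Big[\frac{\varphi(t\bar m)}t-h\bar m\Big].\tag{11}$$

### 4.5 Proof of Proposition 5

Define
$$H_t(h)=\max_{0\le e\le V}\{\varphi(te)/t-he\}.$$
Since $\varphi$ is concave, the bracket in (11) equals $H_t(h)$ when $h=\varphi'(t\bar m)\in[0,\Lambda]$. We can approximate this $h$ in $L^1$ by profiles. We can also make any pair regular by an arbitrarily small shift. Hence, for every profile $\gamma$ and $0<\delta\le t$, there is a profile $h$ with
$$g(t,\gamma)\ge g(t-\delta,\gamma+\delta h)+\frac\delta2\int_\Omega H_t(h)-\delta^2.$$

Take $\delta=1/M$. Starting from $(1,0)$, apply this at $t_i=i/M$ for $i=M,\dots,1$. We obtain profiles $h_i$; put $\gamma=\delta\sum_ih_i$. By (F4), $g(0,\gamma)\ge\int_\Omega\mathsf i(\gamma)$, so
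$$g(1,0)\ge\int_\Omega\Big[\mathsf i(\gamma)+\frac\delta2\sum_iH_{t_i}(h_i)\Big]-\delta.$$

The function $t\mapsto\varphi(te)/t$ is monotone with values in $[0,\Lambda V]$. Thus, at each point of $\Omega$ and for every $e\in[0,V]$,
$$\delta\sum_iH_{t_i}(h_i)\ge\int_0^e\frac{\varphi(z)}z\,dz-\gamma e-\Lambda V\delta.$$
For $0<v\le V$, choose $e=v/(1+\gamma v)$, and take $c=1/v$ in (3). This gives
$$\int_0^e\frac{\varphi(z)}z\,dz-\gamma e\ge\int\log\frac{1+\lambda v}{1+\gamma v}\,d\mu.$$
Taking the supremum over $v$,
$$g(1,0)\ge\int_\Omega[\mathsf i(\gamma)+\Psi_\mu(\gamma)]-O(\delta)\ge\mathcal I(\mu)-O(\delta).$$
Let $M\to\infty$. ∎

## 5. Proof of Theorem 2(a) and (b)

By Theorem 1, only the lower bound is needed.

For a character $\chi$ of a group $G$, put $E_\chi=\mathbb C\chi$ in the complex case and $E_\chi=\{\operatorname{Re}(z\chi):z\in\mathbb C\}$ in the real case. By (F2), we may tie the gains within each $E_\chi$. Call the resulting normalized information $I(G)$.

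If $H$ is a subgroup, then
$$I(G)\ge I(H).\tag{12}$$
Indeed, tie the gains of characters with the same restriction to $H$. Then $J$ becomes a direct sum of copies of the matrix for $H$, one for each coset.

A chain $G_0\subset G_1\subset\cdots$ with successive indices $q$ gives a tower. Choose some characters of $G_0$, and use the spaces $E_\chi$ of their extensions as modes. In the real case we require either that the chosen characters be nonreal, or that all their extensions be real.

For (T1), restrict an extension $\chi'$ of $\chi$ to the coset $x_i+G_d$. This gives $\chi'(x_i)\chi$, so $T_i$ multiplies the coefficient of $\chi$ by the unit scalar $\chi'(x_i)$. For (T2), $\Sigma$ is symmetric and commutes with translations. In the complex case it also commutes with $\sqrt{-1}$. It is therefore a scalar on each $E_\chi$.

Every sequence of abelian groups of growing order has a subsequence that contains either $\mathbb Z_p^d$, with $p$ a fixed prime and $d\to\infty$, or cyclic subgroups of growing order. By (12), it suffices to treat these two families.

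**The groups $\mathbb Z_p^d$.** Take $G_0=\mathbb Z_p^j$, all its nontrivial characters, and bands of one mode. The modes cover a fraction $1-p^{-j}$ of the dimensions. Proposition 5 and monotonicity of $F$ give
$$\liminf_dI(\mathbb Z_p^d)\ge(1-p^{-j})\,\mathcal I(\mu).$$
Let $j\to\infty$.

**Cyclic groups and the cosine basis.** Fix a large integer $a$. Take $G_d=\mathbb Z_{La^4}$, where $L=2^{d+1}$. Use the frequency bands
$$\{ja^4+1,\dots,(j+1)a^4-1\},\qquad0\le j<L.$$
In the real case, opposite frequencies give the same mode. The children of frequency $k$ are $k$ and $k+La^4$, so this is a tower.

Let $\phi$ be a step function on $L$ equal arcs of the circle, with independent values of law $\mu$. In the real case, tie opposite arcs so that $\phi$ is even. Let $J_n(\phi)$ be the circulant matrix with eigenvalues $\phi(2\pi k/n)$. Proposition 5 gives
$$\liminf_{d\to\infty}\frac{\mathbb EF(J_{La^4}(\phi))}{\beta La^4}\ge(1-a^{-4})\,\mathcal I(\mu).\tag{13}$$
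For every $n$, (F2) gives $I(\mathbb Z_n)\ge\mathbb EF(J_n(\phi))/(\beta n)$. It remains to compare different lengths $n\ge La^4$.

Let $\tilde\phi$ be the Fejér mean of $\phi$ of degree $La^2$. It takes values in $[0,\Lambda]$. At distance at least $1/(La)$ from the jumps, it differs from $\phi$ by $O(1/a)$. Only a fraction $O(1/a)$ of the frequencies are closer to a jump. So replacing $\phi$ by $\tilde\phi$ changes $J_n$ by $O(n/a)$ in nuclear norm.

Let $T$ be the Toeplitz matrix of size $\ell=La^3$ with symbol $\tilde\phi$. The matrix $J_n(\tilde\phi)$ has cyclic bandwidth $La^2$. It differs in $O(n/a)$ rows from the direct sum of $\lfloor n/\ell\rfloor$ copies of $T$ and a zero block. Both matrices have operator norm at most $\Lambda$. Hence (F1) gives
$$\frac{F(J_n(\phi))}n=\frac{F(T)}\ell+O(1/a),\tag{14}$$
uniformly in $d$, $\phi$ and $n\ge La^4$. Combine (13) and (14), and let $n$, then $d$, then $a$ tend to infinity. This proves (a).

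The DCT-II vectors are eigenvectors of the adjacency matrix of a path with a loop at each end, with eigenvalues $2\cos(\pi k/n)$. Tie their gains to equal $\phi(\pi k/n)$. The function $\tilde\phi(\theta)$ is a polynomial of degree at most $La^2$ in $2\cos\theta$. The matrix with gains $\tilde\phi(\pi k/n)$ therefore agrees with the Toeplitz matrix outside its first and last $La^2$ rows. So (14) holds for the cosine basis too, which proves (b). ∎

## 6. Proof of Theorem 2(c)

Here rotation invariance replaces the tower. Rotation identities also play a central role in [8].

Let $J=\sum(t\xi_k+\gamma)u_ku_k^*$ with $\gamma$ constant, and put $f_n=\mathbb EF(J)/N$. Pass to a subsequence on which $I_n$ tends to its lower limit and $f_n\to g$ locally uniformly. Define $\psi_n$, $\tau_n$ and regularity as before. By Section 4.5, with $\Omega$ a single point, it suffices to prove (11) at a regular pair. Pass to a further subsequence on which $\psi_n''(0)$ is bounded.

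Let $C_{kl}$ be the real $\beta\times\beta$ posterior cross-covariance of $u_k^*X$ and $u_l^*X$. Put $\nu_k=\operatorname{tr}C_{kk}/\beta$.

**Step 1: nearby gains have nearby variances.** The bound on $\psi_n''(0)$ and exchangeability give $\mathbb E\|C_{12}\|^2=O(1/n)$. By the Lipschitz bound in (F3), $\mathbb E[\|C_{12}\|^2\mid\xi_1,\xi_2]\to0$ uniformly.

When $\xi_1=\xi_2$, replace $u_1,u_2$ by $(u_1\pm\zeta u_2)/\sqrt2$, where $\zeta\in\mathbb K$ and $|\zeta|=1$. This preserves $J$ and the law of the basis. The new cross-covariance is
$$\tfrac12(C_{11}-O_\zeta C_{22}O_\zeta^{\mathsf T})+O(\|C_{12}\|),$$
where $O_\zeta$ is multiplication by $\bar\zeta$. Take $\zeta=1$ and, over $\mathbb C$, average with $\zeta=\sqrt{-1}$. Using (F3) again,
$$\mathbb E[\|C_{11}-\nu_2I\|^2\mid\xi_1,\xi_2]\le o(1)+O(|\xi_1-\xi_2|).\tag{15}$$

**Step 2: averaged variances concentrate.** For an interval $K$, let $P=\sum_{\xi_k\in K}u_ku_k^*$. We claim that $\operatorname{tr}(PC)/N$ concentrates in $L^1$.

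Put $s_0=\sqrt{\gamma/2}$, $J_0=J-s_0^2P$ and $J_s=J_0+s^2P$. Consider the observations $J_0^{1/2}X+W$ and $sPX+W'$, which are equivalent to $Y$ when $s=s_0$. With $y=x-X$, define
$$p(s)=\frac1N\log\int\exp\Big\{\langle W,J_0^{1/2}y\rangle+s\langle W',Py\rangle-\tfrac12\langle y,J_sy\rangle\Big\}\,\mathbb P(dx\mid Z).$$
Then $\mathbb Ep(s)=-\mathbb EF(J_s)/N$ and $p''\ge-O(1)$.

We have $\operatorname{Var}p(s)=O(1/n)$. Conditionally on $(\xi,Z)$, this follows by tensorizing three standard Poincaré inequalities [19]:

- In $(W,W')$, the gradient of $p$ is $O(n^{-1/2})$.
- In $X$, both $\langle X,J_sX\rangle/(2N)$ and its sum with $p$ are convex, with mean squared gradient $O(1/n)$. The convex Poincaré inequality for bounded independent coordinates applies.
- In the basis, the mean squared gradient is $O(1)$. The groups $SO(n)$ and $U(n)$ have Poincaré constants $O(1/n)$, and the sign of the determinant does not affect $p$.

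The conditional mean changes by $O(1/n)$ when one $\xi_k$ changes, by (F1). The same holds when one $Z_j$ changes. Indeed, at fixed $Z$ and $J$ we have $I(X;Y)=I(X_j;Y)+I(X;Y\mid X_j)$. The first term is bounded and the second does not depend on $Z_j$. Efron–Stein completes the variance bound.

For $|s-s_0|\le\epsilon$, the matrix $J_s$ lies between $J-c\epsilon I$ and $J+c\epsilon I$ for a constant $c$. So $\mathbb Ep'(s)$ oscillates by $O(\epsilon+\tau_n(c\epsilon))$ there. Bounding $p'(s_0)$ by difference quotients gives
$$\mathbb E|p'(s_0)-\mathbb Ep'(s_0)|\lesssim\frac1{\epsilon\sqrt n}+\epsilon+\tau_n(c\epsilon).$$
By (7), the left side tends to zero.

Finally, $Np'(s)$ is the posterior average of $\langle W',Py\rangle-s\|Py\|^2$. Given the observations, $J$ and $Z$, its conditional expectation is $s\operatorname{tr}(PC)-2s\operatorname{tr}(PC)$. Jensen's inequality proves the claim.

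**Step 3: conclusion.** Partition $[0,\Lambda]$ into short intervals. By exchangeability, (15) shows that $C_{11}$ is close in $L^1$ to $I$ times the average of the $\nu_k$ whose $\xi_k$ lie in the same interval as $\xi_1$. That average concentrates by Step 2. Let the mesh tend to zero and use the moment bounds of (F3). We obtain
$$\mathbb E\|C_{11}-m(\xi_1)I\|^2\to0,\qquad m(x):=\mathbb E[\nu_1\mid\xi_1=x].$$
By (F1),
$$m'(x)=-t\,m(x)^2-\frac t\beta\,\mathbb E[\|C_{11}-m(x)I\|^2\mid\xi_1=x].$$
Hence $1/m(x)-tx$ is constant in $x$ up to $o(1)$. The calculation preceding (11) now applies, with $\bar m=2\psi'(0)$. ∎

## 7. Proof of Theorem 3 and Corollary 4

Let $v_*$ correspond to $\gamma_*$ in (2), and take $\Lambda=\max\operatorname{supp}\mu$. By compactness and uniqueness, the optimizers in (1) converge to $(\gamma_*,v_*)$ under the vanishing perturbations used below.

**Step 1: an upper bound on the MMSE.** Put
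$$e_n(x)=\frac1n\sum_k\mathbb E[m_k\mid\lambda_k=x],$$
where the expectation is over the other gains and the basis. The normalized MMSE is $\int e_n\,d\mu$. By (F1) and the fourth-moment assumption, the functions $e_n$ are uniformly Lipschitz.

Fix $0\le a<b<\Lambda$. Let $\nu$ be $\mu$ conditioned on $(b,\Lambda]$. For $x\in[a,b]$ and small $\theta>0$, put $\mu_x=\mu+\theta(\delta_x-\nu)$. This law is stochastically smaller than $\mu$, so
$$\frac d{dx}I_n(\mu_x)\ge\frac\theta2e_n(x).$$
By Theorem 2,
$$\limsup_n\int_a^be_n(x)\,dx\le\frac2\theta\big[\mathcal I(\mu_b)-\mathcal I(\mu_a)\big]\le\log\frac{1+bv}{1+av}.$$
Here $v$ is the maximizer for $\mu_b$ at a minimizing $\gamma$ for $\mu_a$. As $\theta\downarrow0$, $v\to v_*$. Thus every uniform limit point of $e_n$ is at most $v_*/(1+xv_*)$ on $[0,\Lambda]$. By (2),
$$\limsup_n\int e_n\,d\mu\le\mathsf m(\gamma_*).\tag{16}$$

**Step 2: posterior laws with a little side information.** We use the erasure perturbation of [20]. Let $\mathcal G=\sigma(Y,J,j)$. Let $\mathcal G_\epsilon$ also reveal each coordinate other than $j$, independently with probability $\epsilon$.

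For measurable $\phi:\mathbb K\to[1/4,3/4]$, let $B_i$ be conditionally independent bits with means $\phi(X_i)$. Put
$$\mathcal J_n(\epsilon)=I(B_j;\mathcal G_\epsilon),\qquad\mathcal J(\gamma)=I(B_1;\sqrt\gamma X_1+W_1).$$

Consider side information that reveals $X_i$ with probability $\epsilon$, reveals $B_i$ with probability $\delta$, and otherwise reveals nothing. Over $\mathbb C$, use the bit with mean $\phi(\zeta_iX_i)$, where $\zeta_i$ is a revealed uniform fourth root of unity. This gives the symmetry required in Section 2 and changes neither $\mathcal J_n$ nor $\mathcal J$.

Write $I_n(\epsilon,\delta)$ for the normalized conditional information. The chain rule and data processing give
$$\mathcal J_n(\epsilon)\le-\beta\,\partial_\delta I_n(\epsilon,\delta)\le\mathcal J_n(\epsilon+\delta).\tag{17}$$
The scalar information is now $(1-\epsilon)\mathsf i-\delta\mathcal J/\beta$. By Theorem 2,
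$$\lim_n\frac\beta\delta\big[I_n(\epsilon,0)-I_n(\epsilon,\delta)\big]$$
lies between the values of $\mathcal J$ at minimizers of the two variational problems. It therefore tends to $\mathcal J(\gamma_*)$ as $\epsilon,\delta\to0$. Integrating (17) for the parameter pairs $(0,\epsilon)$ and $(\epsilon,\epsilon)$ gives
$$\lim_{\epsilon\downarrow0}\limsup_n|\mathcal J_n(\epsilon)-\mathcal J(\gamma_*)|=0.$$

Choose $\epsilon_n\to0$ slowly enough for a countable $L^1$-dense family of functions $\phi$, and put $\mathcal G'=\mathcal G_{\epsilon_n}$. With $h_2$ the binary entropy, for every $\phi$ with values in $[1/4,3/4]$,
$$\mathbb Eh_2(\mathbb E[\phi(X_j)\mid\mathcal G'])\to\mathbb Eh_2(\mathbb E[\phi(X_1)\mid Y_*]).$$

Apply this to $\frac13+\theta\phi$, for any bounded $\phi$ and all small $\theta$. Every Taylor coefficient of $h_2$ at $1/3$ is nonzero. So every limit law of $\mathbb E[\phi(X_j)\mid\mathcal G']$ has the moments of the bounded variable $\mathbb E[\phi(X_1)\mid Y_*]$. By $L^2$ approximation and Cramér–Wold, for every square-integrable vector-valued $\phi$,
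$$\mathbb E[\phi(X_j)\mid\mathcal G']\to\mathbb E[\phi(X_1)\mid Y_*]\quad\text{in law and in second moments}.\tag{18}$$

**Step 3: removing the side information.** By (18), the normalized MMSE given $\mathcal G'$ tends to $\mathsf m(\gamma_*)$. Since $\mathcal G\subset\mathcal G'$, (16) shows that the MMSE given $\mathcal G$ has the same limit, and that
$$\mathbb E[X_j\mid\mathcal G']-\mathbb E[X_j\mid\mathcal G]\to0\quad\text{in }L^2.\tag{19}$$

The scalar posteriors form an exponential family with sufficient statistic $x$, so each is determined by its mean. Hence, for bounded $\phi$, the variable $\mathbb E[\phi(X_1)\mid Y_*]$ can be approximated in $L^2$ by bounded Lipschitz functions of $\mathbb E[X_1\mid Y_*]$.

By (18) and (19), the same functions of $\mathbb E[X_j\mid\mathcal G]$ asymptotically approximate $\mathbb E[\phi(X_j)\mid\mathcal G']$. Its best $\mathcal G$-measurable approximation is $\mathbb E[\phi(X_j)\mid\mathcal G]$. Their difference therefore tends to zero in $L^2$, and (18) gives the asserted convergence in law.

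**Step 4: generic uniqueness.** Multiply all gains by $s>0$. By Theorem 2 and (F1), $\mathcal I$ is concave in $s$, hence differentiable outside a countable set. At a point of differentiability, each minimizer $\gamma$ gives a function $\mathsf i(\gamma)+\Psi(\gamma)$ of $s$ that touches $\mathcal I$ from above. Its derivative is
$$\frac12\int\frac{\lambda v}{1+s\lambda v}\,d\mu,$$
which is strictly increasing in $v$. So $v$ is determined, and $\gamma$ is determined by (2).

For subsampling, submodularity makes $I_n$ concave in $\rho$. The same argument applies, with derivative $\frac12\log(1+sv)$. This proves Theorem 3. ∎

For Corollary 4, put $\pi_j=\mathbb P(X_j\ne0\mid Y,J,j)$. The minimum of
$$n^{-1}\mathbb E\big[\alpha|S\setminus\hat S|+(1-\alpha)|\hat S\setminus S|\big]$$
is $\mathbb E\min\{\alpha\pi_j,(1-\alpha)(1-\pi_j)\}$. By Theorem 3, this converges to the same expression with $\pi_*$, uniformly in $\alpha$. The choice $\alpha=1/2$ gives the first claim. The minimax theorem gives the second. ∎
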